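# Type II rupture in finite time for the thin film equation with mobility exponent $0<n<2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the thin film equation
$$\partial_t h+\partial_x(h^n\partial_x^3h)=0$$
on an interval, with no-flux or pressure boundary conditions. For every $0<n<2$ we construct smooth, strictly positive solutions that touch zero at a finite time $T$, with quantized speeds
$$\min_x h(t,x)=(T-t)^{\frac{\ell}{\gamma}+o(1)},\qquad \gamma=\min\big(1,\tfrac52-n\big),\quad \ell\in\mathbb N,\ \ell\gg1 .$$
They concentrate the stationary state $Q(z)=1+z^2$. To our knowledge, rupture had been proved only for $n<\frac12$. The new range contains the Hele-Shaw exponent $n=1$. The curvature of our solutions stays bounded, and for such ruptures under no-flux conditions the range $n<2$ is optimal. The proof carries Collot's construction of type II blow-up for the supercritical heat equation over to a degenerate equation of order four.

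## 1. Introduction

### 1.1. The thin film equation

The height $h$ of a thin viscous layer driven by surface tension solves
$$\text{(TF)}\qquad \partial_t h+\partial_x(h^n\partial_x^3h)=0,\qquad x\in(-1,1),\quad n>0 .$$
The exponent $n=1$ describes a thin neck in a Hele-Shaw cell [9], and $n=3$ a film on a solid without slip. At $x=\pm1$ we impose either no-flux conditions or, for a given $P\in\mathbb R$, the pressure conditions of [9]:
$$\text{(N)}\quad \partial_xh=\partial_x^3h=0,\qquad\qquad \text{(P)}\quad h=1,\ \ \partial_x^2h=P .$$

A smooth datum is called compatible if it satisfies the compatibility conditions of all orders. This holds if, near each endpoint, it is a polynomial of degree at most two satisfying the boundary conditions. By standard parabolic theory [2], a positive compatible datum generates a unique maximal smooth positive solution. On compact time intervals it depends continuously on the datum in $C^\infty$.

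The energy $\int(\frac12|\partial_xh|^2+Ph)$, with $P=0$ in case (N), does not increase. This gives Hölder bounds, and Schauder estimates then continue the solution as long as it stays away from zero, see [4]. Hence a finite maximal time $T$ means
$$\liminf_{t\to T}\ \min_x h(t,x)=0 .$$
We then say that the solution *ruptures* at time $T$.

The equation has the stationary states
$$\varepsilon Q\Big(x\sqrt{a/\varepsilon}\Big)=\varepsilon+ax^2,\qquad Q(z)=1+z^2,\quad \varepsilon,a>0 .$$
As $\varepsilon\to0$ they concentrate onto the degenerate state $ax^2$.

### 1.2. Rupture for (TF)

There is no maximum principle for (TF), and it is a long-standing problem to decide for which $n$ a positive solution can rupture; see [6, 15]. Bernis and Friedman [4] excluded rupture for $n\ge4$. Bertozzi, Brenner, Dupont and Kadanoff [7] lowered this bound to $n\geq\frac72$. In the other direction, Beretta, Bertsch and Dal Passo [3] proved that rupture can occur for $n<\frac12$. We know of no proof for any $n\geq\frac12$, unless the fluid is pumped out through the boundary at a prescribed rate.

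The case $n=1$ has received particular attention as a model of droplet breakup. Finite time rupture was found by numerics and formal asymptotics in [11] for (P) and in [1] without forcing. For (P) with $P>2$, Constantin, Elgindi, Nguyen and Vicol [10] proved that pinch-off occurs in finite or infinite time, without deciding between the two. Singularities with a parabolic inner profile appear formally in [5, 7].

### 1.3. Outlook on type II singularities for other problems

Concentration of a stationary state at quantized speeds was discovered for the supercritical heat equation by Herrero and Velázquez [13]. Collot [8], building on [16, 17], constructed such solutions without comparison arguments. His proof has three ingredients:

- an approximate profile described by many modulation parameters;
- an energy of very high order, which controls the remainder;
- Brouwer's theorem, which selects the unstable parameters.

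Related constructions exist for the Stefan problem [12] and the Keller–Segel system [14].

We take this scheme from [8]. Here the principal part is quasilinear and degenerates at the singularity. We therefore replace the powers of the linearized operator by powers of $\partial_t$.

### 1.4. Statement of the result

**Theorem 1.1 (Finite time rupture for $0<n<2$).** *Let $0<n<2$ and $\gamma=\min(1,\frac52-n)$. Impose (N), or (P) with any $P\in\mathbb R$. There is $\ell_0(n)$ with the following property. For every integer $\ell\ge\ell_0(n)$ and every small enough $T>0$, there exists a smooth, even, strictly positive compatible datum whose solution $h$ ruptures at time $T$, with:*

*(i) Rupture speed: $\varepsilon(t):=\min_x h(t,x)=h(t,0)$ satisfies*
$$\lim_{t\to T}\frac{(T-t)\dot\varepsilon(t)}{\varepsilon(t)}=-\frac\ell\gamma .$$
*If $n\ne\frac32$, then $\varepsilon(t)=(c+o(1))(T-t)^{\ell/\gamma}$ for some $c>0$.*

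*(ii) Concentration of the stationary state: for some $a_*>0$,*
$$\varepsilon(t)^{-1}h\big(t,\sqrt{\varepsilon(t)}\,z\big)\to1+a_*z^2\quad\text{in }C^2_{\rm loc}(\mathbb R)\text{ as }t\to T .$$

*(iii) Bounded curvature and single point rupture: $h(t)$ converges in $C^2([-1,1])$ to a function $h^*$ with $C^{-1}x^2\le h^*\le Cx^2$.*

*Comments on Theorem 1.1*

*1. On the range of $n$.* Under (N) with $n\ge2$, no solution ruptures with bounded curvature (Lemma A.1). So under (N), rupture with bounded curvature occurs if and only if $n<2$. Rupture with unbounded curvature for $2\le n<\frac72$ remains open.

*2. On the speeds.* A self-similar rupture with tail $x^2$ would have $\varepsilon\simeq(T-t)^{1/(2-n)}$. Our solutions concentrate much faster, and are of type II in this sense. The law changes at $n=\frac32$, where $\int z^2Q^{-n}dz$ passes from divergent to convergent. The data are selected by adjusting $\ell$ parameters, and we do not claim stability.

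*3. Other settings.* Under (N), the solutions extend to smooth periodic solutions on the line. As functions of one variable, they also give rupture for $\partial_th+\operatorname{div}(h^n\nabla\Delta h)=0$ on a torus of any dimension.

### 1.5. Notations

*Numerology.* We set
$$d=\min(1,2-n),\qquad p=\ell/\gamma,\qquad s=T-t .$$
We shall use $K$ time derivatives. If $n\le\frac32$, let $K=\ell+1$. If $n>\frac32$, fix $\vartheta$ with $\max(\frac34,\gamma)<\vartheta<\frac74-\frac n2$ and let $K=\lfloor\vartheta p\rfloor$, so that $K<p$. We choose $\ell_0(n)$ so that for $\ell\ge\ell_0(n)$,
$$pd\ge16,\qquad \ell+1\le K\le p+1,\qquad K-3\ge\tfrac34p, \tag{1.1}$$
$$\big(\tfrac72-n\big)p\ge2K+3\quad\text{if }n\ne\tfrac32 . \tag{1.2}$$
Next, $\eta>0$ is small in terms of $n$ and $\ell$, and
$$\sigma=\frac\eta8,\qquad \mu=\frac1{p+\eta/2},\qquad \frac1{p-\eta}\le\nu\le\frac{1+1/(8K)}{p+\eta}. \tag{1.3}$$
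We choose $\eta$ with $d/\mu\notin\mathbb N$, and $\nu$ irrational. Then
$$\mu<\nu\le\tfrac d8,\qquad (K-1)\mu<1,\qquad \tfrac34\le(K-3)\nu,\qquad (K-2)\nu<1 . \tag{1.4}$$
The gain in the modulation equations is measured by
$$\omega(s)=s^\sigma\ \text{ if }n\neq\tfrac32,\qquad \omega(s)=|\log s|^{-1}\ \text{ if }n=\tfrac32 .$$

*Notations for the analysis.* All solutions are even. We work on $[0,1]$, and a prime means $\partial_x$. The smooth even cut-off $\chi$ satisfies $0\le\chi\le1$, equals $1$ on $[-\frac12,\frac12]$, and is supported in $(-1,1)$.

The constants are chosen in the order $\ell,\eta,\nu,\delta,x_0,A,T$. Implicit constants in $\lesssim$ and $\simeq$ may depend on $n,\ell,\eta,\nu,P$, and from Section 4 on also on $A$. They never depend on $T$ or on the parameter $\zeta$ of the data.

### 1.6. Strategy of the proof

*(i) The parameters.* The modulation parameters are the time derivatives of $y=\varepsilon^\gamma$, where $\varepsilon=h(t,0)$. At leading order they obey $\partial_t^Ky=0$. The solution $y=s^\ell$ of this equation has $\ell$ unstable directions $1,s,\dots,s^{\ell-1}$.

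*(ii) The remainder.* In the regime $\varepsilon\approx s^p$, each time derivative costs only the small power $h^{-\nu}$. Integrating the equation in $x$ gains a fixed power of $h$, because $n<2$. This gives pointwise bounds on the lower derivatives. An $H^1$ estimate controls the highest ones.

*(iii) Closing the system.* For $n<\frac32$ the energy bounds $\partial_t^Ky$ directly. For $n\ge\frac32$ we test the equation against $x$. The region $x\simeq\sqrt\varepsilon$ then produces $\partial_t^K(\varepsilon^{5/2-n})$, with a logarithmic factor when $n=\frac32$.

Section 2 contains the basic identities and Section 3 the initial data. In Section 4 we state the main proposition and deduce Theorem 1.1. Section 5 proves the proposition.

## 2. Preliminaries on the time derivatives

### 2.1. The hierarchy and its energy

For a smooth, even, positive solution we define
$$u_j=\partial_t^jh,\quad \varepsilon_j=u_j(t,0),\quad \tilde u_j=u_j-\varepsilon_j,\quad M_j=\int_0^xu_j,\quad \mathcal E_k=\sum_{j=1}^k\int_0^1|u_j'|^2 ,$$
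and write $\varepsilon=\varepsilon_0$. Integrating (TF) from $0$ gives $h'''=-h^{-n}M_1$. Differentiating $j$ times in $t$, we get
$$u_j'''=-h^{-n}(M_{j+1}+F_j). \tag{2.1}$$
Here $F_0=0$, and $F_j$ is a fixed linear combination of the monomials
$$M_{j_0}\prod_{i=1}^r\frac{u_{j_i}}h,\qquad r\ge1,\quad 1\le j_0,\dots,j_r\le j,\quad j_0+\dots+j_r=j+1 . \tag{2.2}$$

**Lemma 2.1 (Energy inequality).** *For $1\le j\le k$,*
$$\frac{\rm d}{{\rm d}t}\int_0^1|u_j'|^2\le\frac12\int_0^1h^{-n}F_j^2, \tag{2.3}$$
$$|\varepsilon_j|\le\mathcal E_k^{1/2},\qquad |\tilde u_j|\le x^{1/2}\mathcal E_k^{1/2},\qquad |M_j-\varepsilon_jx|\le x^{3/2}\mathcal E_k^{1/2}. \tag{2.4}$$

*Proof.* For $j\ge1$ we have $u_j'=M_j=0$ at $x=0$. At $x=1$ we have $u_j'=M_j=0$ under (N), and $u_j=u_j''=0$ under (P). Two integrations by parts therefore give
$$2\int u_j'u_{j+1}'=2\int u_j'''M_{j+1}=-2\int h^{-n}(M_{j+1}+F_j)M_{j+1}\le\frac12\int h^{-n}F_j^2 .$$
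Under both boundary conditions $u_j$ vanishes somewhere in $[0,1]$. So (2.4) follows from the Cauchy–Schwarz inequality. ∎

### 2.2. The contribution of the core

Given numbers $\varepsilon>0$ and $\varepsilon_1,\varepsilon_2,\dots$, let $y=y_0=\varepsilon^\gamma$, and let $y_j$ be the value of $\partial_t^j(\varepsilon^\gamma)$ given by the chain rule. Then
$$\frac{y_j}y=\gamma\frac{\varepsilon_j}\varepsilon+\Big(\text{a polynomial in }\frac{\varepsilon_1}\varepsilon,\dots,\frac{\varepsilon_{j-1}}\varepsilon\text{ of total index }j\Big). \tag{2.5}$$
In particular, the bounds $|\varepsilon_i|\lesssim\varepsilon s^{-i}$ for $i\le j$ are equivalent to the bounds $|y_i|\lesssim ys^{-i}$ for $i\le j$.

Let $F_j^0$ be obtained from $F_j$ by replacing $u_i$ with $\varepsilon_i$ and $M_i$ with $\varepsilon_ix$ for $i\geq1$, leaving $h$ unchanged. Under the above bounds, and if $|h|\gtrsim\varepsilon$,
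$$|F_j^0|\lesssim x\,\varepsilon^2|h|^{-1}s^{-j-1}. \tag{2.6}$$
We shall often use that, for $\varepsilon\le\frac12$,
$$\int_0^1x^2(\varepsilon+x^2)^b\,dx\lesssim\begin{cases}\varepsilon^{b+3/2}&\text{if }b<-\frac32,\\ |\log\varepsilon|\,(1+\varepsilon^{b+3/2})&\text{for any fixed }b.\end{cases} \tag{2.7}$$
The next lemma allows complex values, for use in Section 3.

**Lemma 2.2 (Testing against $x$).** *Let $1\le j<K$, $0<x_1\le1$ and $0<\varepsilon\le s^3$, with $s$ small enough in terms of $x_1$. Let $\varepsilon_1,\dots,\varepsilon_{j+1}\in\mathbb C$ satisfy $|\varepsilon_i|\lesssim\varepsilon s^{-i}$ for $i\le j$. Let $h:[0,x_1]\to\mathbb C$ be continuous and satisfy, for some $a\simeq1$,*
$$|\arg h|\le\tfrac\pi4,\qquad |h|\simeq\varepsilon+x^2,\qquad |h-\varepsilon-ax^2|\lesssim x^{2+\sigma}.$$

*(i) Suppose $n>\frac32$. Let $0\le\phi\le1$ with $\phi=1$ on $[0,x_1/2]$, and set*
$$I=\int_0^{x_1}\phi\,x\,h^{-n}(\varepsilon_{j+1}x+F_j^0)\,dx .$$
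*Then the coefficient of $\varepsilon_{j+1}$ in $I$ is nonzero, and $|y_{j+1}|\lesssim|I|+\omega(s)\,ys^{-j-1}$.*

*(ii) Suppose $n=\frac32$. Then*
$$\Big|\int_0^{x_1}\chi(x/s)\,x^2h^{-3/2}dx\Big|\gtrsim|\log s|,\qquad \int_0^{x_1}x\,|h|^{-3/2}|F_j^0|\,dx\lesssim\varepsilon s^{-j-1}.$$

*Proof.* (i) Write
$$\varepsilon_{j+1}x+F_j^0=x\sum_{r=0}^jq_rh^{-r},\qquad q_0=\varepsilon_{j+1},\qquad |q_r|\lesssim\varepsilon^{r+1}s^{-j-1}\ \ (r\ge1).$$
Let
$$J_r=\int_0^\infty x^2(\varepsilon+ax^2)^{-n-r}dx\simeq\varepsilon^{\gamma-1-r}.$$
By scaling, $\varepsilon_1J_0=B\,y_1$, where $B\simeq1$ depends only on $a$ and $n$. Differentiate this identity formally $j$ times in $t$, with $a$ fixed. By the definition of $F_j$, the result is the algebraic identity $\sum_rq_rJ_r=B\,y_{j+1}$.

We may assume $\sigma\le n-\frac32$. Replacing $\varepsilon+ax^2$ by $h$ on $[0,x_1]$ changes $J_r$ by at most
$$C\int_0^\infty x^{2+\sigma}(\varepsilon+x^2)^{-n-r}dx\lesssim\varepsilon^{\sigma/2}J_r .$$
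The region $x\ge x_1/2$ contributes at most $C(x_1)$, which is below $\varepsilon^{\sigma/2}J_r$ for small $s$. Hence
$$\int_0^{x_1}\phi\,x^2h^{-n-r}dx=(1+O(s^\sigma))J_r .$$
This shows that the coefficient of $\varepsilon_{j+1}$ is nonzero, and that
$$|I-By_{j+1}|\lesssim s^\sigma\big(\varepsilon^{\gamma-1}|\varepsilon_{j+1}|+ys^{-j-1}\big).$$
By (2.5), $\varepsilon^{\gamma-1}|\varepsilon_{j+1}|\lesssim|y_{j+1}|+ys^{-j-1}$. Absorbing the term $s^\sigma|y_{j+1}|$ gives (i).

(ii) We have $\operatorname{Re}h^{-3/2}\gtrsim(\varepsilon+x^2)^{-3/2}$. Integrating over $s^{3/2}\le x\le s/2$ gives the first bound. The second follows from (2.6) and (2.7). ∎

## 3. The approximate rupture profile

We now construct data close to $\varepsilon+x^2$ near the origin, with prescribed time derivatives at $x=0$. For this we solve (2.1) as a system of ordinary differential equations in $x$. The result plays the role of the profile $Q_b$ of [8].

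Let $0<\delta\le\frac1{4\ell}$. For $\zeta=(\zeta_0,\dots,\zeta_{\ell-1})\in\mathbb R^\ell$ with $|\zeta|\le2\delta$, set
$$Y_\zeta(t)=T^{\gamma\eta/2}\Big(s^\ell+\sum_{i<\ell}\zeta_iT^{\ell-i}s^i\Big).$$

**Proposition 3.1 (Well prepared data).** *There is $A\ge1$ such that, for all small $T$, there is a continuous family $\zeta\mapsto h_\zeta\in C^\infty([-1,1])$ of even, positive, compatible data whose solutions satisfy at $t=0$:*

*(i) Parameters: $y_j=\partial_t^jY_\zeta(0)$ for $j\le\ell$, and $|y_j|\lesssim\omega(T)\,yT^{-j}$ for $\ell<j\le K$.*

*(ii) Pointwise bounds: $A^{-1}x^2\le\tilde u_0\le Ax^2$, and $|\tilde u_j|\le Ax^{2-2j\nu}$ for $1\le j\le K-3$.*

*(iii) Energies: $\mathcal E_k\le A$ for $k\le K$, except when $n=\frac32$ and $k\in\{K-1,K\}$. In that case $\mathcal E_k\le A\varepsilon^2T^{-2k-1}$.*

*Proof.* Define $\varepsilon,\varepsilon_1,\dots,\varepsilon_\ell$ by the equalities in (i). Then
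$$\varepsilon\simeq T^{p+\eta/2}=T^{1/\mu},\qquad |\varepsilon_j|\lesssim\varepsilon T^{-j}\simeq\varepsilon^{1-j\mu}. \tag{3.1}$$
Let $x_0\le\frac12$ be small, and let $T$ be small in terms of $x_0$. The implicit constants in Steps 1 and 2 do not depend on $x_0$.

**Step 1. A fixed point problem.** Consider continuous functions $g=(g_0,\dots,g_{K-1}):[0,x_0]\to\mathbb C^K$ with
$$\|g\|:=\max_j\ \sup_x\ x^{-2+2j\mu-\sigma}|g_j(x)|\le1 .$$
Put $w=\varepsilon+x^2$, and define
$$h=u_0=w+g_0,\qquad u_j=\varepsilon_j+g_j,\qquad M_j=\int_0^xu_j\quad(1\le j<K).$$
Define $M_K=\varepsilon_Kx$ if $n\ne\frac32$, and $M_K=\varepsilon_Kx\chi(x/T)$ if $n=\frac32$. For $0\le j<K$ set
$$G_j=h^{-n}(M_{j+1}+F_j).$$
For small $x_0$, the function $h$ satisfies the hypotheses of Lemma 2.2 with $a=1$ and $x_1=x_0$.

It remains to define $\varepsilon_{\ell+1},\dots,\varepsilon_K$. If $n<\frac32$, take $\varepsilon_K=0$. If $n\ge\frac32$, determine $\varepsilon_{j+1}$ successively, for $j=\ell,\dots,K-1$, by
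$$\int_0^{x_0}xG_j\,dx=0 . \tag{3.2}$$
By Lemma 2.2 with $s=T$, this linear equation for $\varepsilon_{j+1}$ has a unique solution. We claim that
$$|y_{j+1}|\lesssim\omega(T)\,yT^{-j-1}. \tag{3.3}$$
By (2.5), this extends (3.1) to the index $j+1$.

To prove (3.3), suppose that (3.1) holds up to the index $j$. For $1\le i\le j$ we then have $|\varepsilon_i|\lesssim w^{1-i\mu}$. Also $|g_i|\le w^{1-i\mu+\sigma/2}$ for all $i<K$. So the terms of $M_{j+1}+F_j$ containing some $g_i$ with $i\ge1$ are $O(xw^{1-(j+1)\mu+\sigma/2})$.

Since $j\geq\ell$, we have $\gamma-(j+1)\mu+\sigma/2<0$. By (2.7), these terms contribute $O(\varepsilon^{\sigma/2}yT^{-j-1})$ to (3.2). Now (3.3) follows from Lemma 2.2(i) if $n>\frac32$, and from Lemma 2.2(ii) if $n=\frac32$.

Finally, define $g^+$ by
$$(g_j^+)'''=-G_j,\qquad g_j^+(0)=(g_j^+)'(0)=0,$$
together with $(g_0^+)''(0)=0$ and $(g_j^+)''(x_0)=0$ for $j\ge1$.

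**Step 2. Estimates.** Let $e_j=d-(j+1)\mu$, which is never zero. By (1.1)–(1.3), for $0\le j<K$:

- $e_j>-\frac34$ always;
- $e_j<-\frac12$ if $n\ge\frac32$ and $j\ge\ell$;
- $e_j>-\frac12$ in all other cases.

We first leave aside the term $M_K$ when $n=\frac32$. From (2.2) and (3.1),
$$|G_j|\lesssim xw^{1-n-(j+1)\mu}\lesssim x^{2e_j-1}.$$
For $j=0$ this gives $|g_0^+|\lesssim x^{2+2e_0}\le x^{2+2\mu}$. For $j\ge1$ it gives $|(g_j^+)''|\lesssim x^{2\min(e_j,0)}$. We claim that
$$|(g_j^+)'|\lesssim x^{1+2\min(e_j,0)}\qquad(j\geq1). \tag{3.4}$$
If $e_j>-\frac12$, integrate from $0$. If $e_j<-\frac12$, then $(g_j^+)'(x_0)=\int_0^{x_0}xG_j=0$ by (3.2), and we integrate from $x_0$. This proves (3.4). Since $\min(e_j,0)\ge-(j-1)\mu$, we obtain $|g_j^+|\lesssim x^{2-2j\mu+2\mu}$ for all $j$.

When $n=\frac32$, the term $M_K$ adds $O(\varepsilon T^{-K}x^{-2}\mathbf 1_{x\le T})$ to $G_\ell$. Integrating twice from $x_0$, we see that it adds
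$$O\big(\varepsilon T^{-K}\log_+(T/x)\big) \tag{3.5}$$
to the bound (3.4) for $j=\ell$. It thus adds to the bound on $g_\ell^+$ at most
$$C\varepsilon T^{-\ell}\min\big(1,(x/T)^{1/2}\big)\lesssim x^{\eta/2}\le x^{2-2\ell\mu+2\sigma}.$$
Here we used $\varepsilon T^{-\ell}\simeq T^{\eta/2}$ and $2-2\ell\mu=\eta\mu$.

In all cases $\|g^+\|\lesssim x_0^\sigma$. We fix $x_0$ so that $\|g^+\|\le\frac18$.

**Step 3. The fixed point.** Each value $g_j^+(x)$ depends holomorphically on $g$ in the unit ball. By Cauchy's estimate, the map $g\mapsto g^+$ is $\frac14$-Lipschitz on the ball of radius $\frac12$. So it has a unique fixed point there. This fixed point is real and depends continuously on $\zeta$.

The corresponding $u_j$ and $M_j$ solve (2.1) for $j<K$, and $M_j'=u_j$. For fixed $T$ this is a regular system of ordinary differential equations. It is invariant under the reflection that makes $u_j$ even and $M_j$ odd, and $u_j'(0)=M_j(0)=0$. Hence $g_0$ extends to a smooth even function, which depends continuously on $\zeta$ in $C^\infty$.

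**Step 4. Localization.** Fix a smooth even function $H$ that equals $x^2$ for $|x|\le\frac12$ and is positive for $0<|x|\le1$. Near $x=1$, let it be a polynomial of degree at most two satisfying the boundary conditions. Set
$$h_\zeta=H+\chi(x/x_0)(\varepsilon+g_0).$$
For small $T$ this datum is positive and compatible, and $h_\zeta-\varepsilon$ is comparable to $x^2$.

Equation (2.1) determines $M_{j+1}$ from $u_0,\dots,u_j$. So on $[0,x_0/2]$ the time derivatives of the solution at $t=0$ are the functions $u_j$ constructed above, with $u_K=M_K'$. This proves (i).

On $[0,x_0/2]$, (ii) follows from $\|g\|\le1$ and $\mu<\nu$. The right side of (3.4) is square integrable since $e_j>-\frac34$, and $u_K'=0$ there if $n\neq\frac32$. If $n=\frac32$, the term (3.5) has $L^2$ norm $O(\varepsilon T^{-K+1/2})$, and $u_K'$ has $L^2$ norm $O(\varepsilon T^{-K-1/2})$.

On $[x_0/2,x_0]$ the differential system and its solution are bounded uniformly in $T$. So on $[x_0/2,1]$ the datum $h_\zeta$ is uniformly positive and uniformly bounded in every $C^k$. All time derivatives up to order $K$ are therefore uniformly bounded in $C^1([x_0/2,1])$. Since $\varepsilon T^{-K+1/2}\ge1$ when $n=\frac32$, we obtain (ii) and (iii) with $A$ depending on $x_0$. ∎

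## 4. Main proposition and proof of Theorem 1.1

### 4.1. The trapped regime and the main proposition

We expand the Taylor polynomial of $y$ at time $t$ around the time $T$. That is, we define $c_0(t),\dots,c_{K-1}(t)$ by the following identity in $r$:
$$\sum_{j<K}y_j\frac{(s-r)^j}{j!}=\sum_{i<K}c_ir^i . \tag{4.1}$$
When $c_\ell>0$ we set
$$U_i=\frac{c_is^{i-\ell}}{c_\ell}\ \ (i\ne\ell),\qquad U^u=(U_0,\dots,U_{\ell-1}),\qquad D=\frac{s^{K-\ell}y_K}{c_\ell}.$$
By Proposition 3.1(i), $c_\ell(0)>0$ and
$$|U^u(0)-\zeta|+\sum_{i>\ell}|U_i(0)|+|D(0)|\lesssim\omega(T). \tag{4.2}$$

**Definition 4.1 (Trapped solutions).** The solution with datum $h_\zeta$ is *trapped* on an interval $[0,t_1]\subset[0,T)$ if it exists on this interval and satisfies there:

- (T1) $c_\ell>0$, $|U^u|\le\delta$, $|D|\le\delta$, and $|U_i|\le\delta$ for $\ell<i<K$.
- (T2) $(2A)^{-1}x^2\le\tilde u_0\le2Ax^2$, and $|\tilde u_j|\le2Ax^{2-2j\nu}$ for $1\le j\le K-3$.
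- (T3) $\mathcal E_{K-2}\le2A$.

A trapped solution satisfies $\min h=\varepsilon$ and $h\simeq\varepsilon+x^2$.

**Proposition 4.2 (Existence of a solution trapped up to time $T$).** *For $\delta$ small enough and then $T$ small enough, there is $\zeta$ such that the solution with datum $h_\zeta$ is trapped on every interval $[0,t_1]$, $t_1<T$. It satisfies $|D|\lesssim\omega(s)$.*

### 4.2. End of the proof of Theorem 1.1 using Proposition 4.2

**Lemma 4.3 (Modulation).** *For $\delta$ and then $T$ small enough, a trapped solution satisfies, for $0\le j\le K$,*
$$\Big|\frac{s\dot c_\ell}{c_\ell}\Big|\le|D|,\qquad |s\dot U_i-(\ell-i)U_i|\le2|D|, \tag{4.3}$$
$$y\simeq c_\ell s^\ell,\qquad \Big|\frac{s\dot\varepsilon}\varepsilon+p\Big|\le\eta,\qquad |\varepsilon_j|\lesssim\varepsilon s^{-j}, \tag{4.4}$$
$$s^{p+\eta}\le\varepsilon\le s^{p-\eta},\qquad s^{-j}\le\varepsilon^{-j\nu}\le s^{-j-1/8}. \tag{4.5}$$

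*Proof.* Differentiating (4.1) in time gives
$$\sum_i\dot c_ir^i=y_K\frac{(s-r)^{K-1}}{(K-1)!}.$$
Hence $|\dot c_i|\le s^{K-1-i}|y_K|$, which yields (4.3).

Differentiating (4.1) in $r$ at $r=s$, and using the bound on $D$ when $j=K$, we get
$$y_j=(-1)^jc_\ell s^{\ell-j}\big(\ell(\ell-1)\cdots(\ell-j+1)+O(\delta)\big).$$
The constants here depend only on $K$. With (2.5), this gives (4.4) once $\delta$ is small in terms of $\eta$ and $K$.

The first part of (4.5) holds at $t=0$ by (3.1). It propagates by the second bound in (4.4). The second part then follows from (1.3). ∎

**Lemma 4.4 (Improved pointwise bounds).** *A trapped solution satisfies*
$$|\tilde u_j|\lesssim x^{2-2(j-1)\nu}\qquad\text{for }1\le j\le K-2 . \tag{4.6}$$
*Moreover, with $a(t)=\frac12h''(t,0)\simeq1$,*
$$\|u_1\|_{C^2}\lesssim1,\qquad |h-\varepsilon-ax^2|\lesssim x^{2+d}. \tag{4.7}$$

*Proof.* For $j=K-2$, (4.6) follows from (2.4), (T3) and $(K-3)\nu\ge\frac34$.

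For $j\le K-2$, Lemma 4.3 and (1.4) give
$$|\varepsilon_j|\lesssim\varepsilon^{1-j\nu}\le h^{1-j\nu}. \tag{4.8}$$
With (T2), it follows that $|u_j|\lesssim h^{1-j\nu}$ and $|M_j|\lesssim xh^{1-j\nu}$ for $1\le j\le K-2$. By (2.1) and (2.2), for $0\le j\le K-3$,
$$|u_j'''|\lesssim xh^{1-n-(j+1)\nu}\lesssim x^{2d-2(j+1)\nu-1}\le x^{d-1-2(j-1)\nu}.$$
For $j=0$ this gives the second bound in (4.7).

Now let $1\le j\le K-3$. On $[\frac12,1]$ both $u_j$ and $u_j'''$ are bounded, hence so are $u_j'$ and $u_j''$. Integrating from $x=1$ gives
$$|u_j''|\lesssim x^{-2(j-1)\nu}.$$
For $j=1$ this is the first bound in (4.7). Next integrate from $0$ if $2(j-1)\nu<1$, and from $1$ if $2(j-1)\nu>1$. Equality is excluded because $\nu$ is irrational. We get $|u_j'|\lesssim x^{1-2(j-1)\nu}$. Since $(j-1)\nu<1$, one more integration from $0$ gives (4.6). ∎

*Proof of Theorem 1.1.* Take the solution given by Proposition 4.2. It is smooth and positive on $[0,T)$, and $\varepsilon\to0$ by (4.5).

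In the time $\tau=-\log s$, (4.3) reads $\partial_\tau U_i=(\ell-i)U_i+O(D)$. Here $U_i$ is bounded and $D\to0$. Integrating forward for $i>\ell$, and from $\tau=+\infty$ for $i<\ell$, we find that $U_i\to0$. Hence
$$y=c_\ell s^\ell(1+o(1)),\qquad \dot y=-\ell c_\ell s^{\ell-1}(1+o(1)).$$
This gives the limit in (i). If $n\ne\frac32$, then $|D|/s$ is integrable. So $c_\ell$ has a finite positive limit by (4.3), which completes (i).

By (4.7), $h(t)$ converges in $C^2$. With (T2) this gives (iii), and $a(t)\to a_*>0$. The rescaled function in (ii) has value $1$ and slope $0$ at $z=0$. Its second derivative $h''(t,\sqrt\varepsilon z)$ tends to $2a_*$ locally uniformly. This proves (ii). ∎

## 5. Proof of Proposition 4.2

In Subsections 5.1–5.3, $h$ is a trapped solution. By (4.5), $|\log\varepsilon|\simeq|\log s|$.

### 5.1. The nonlinear term

**Lemma 5.1.** *For $1\le k\le K$,*
$$|F_k-F_k^0|\lesssim xh^{1-k\nu}+x\varepsilon s^{-k-1/8}+x^{3/2}h^{-2\nu}\mathcal E_k^{1/2}. \tag{5.1}$$

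*Proof.* Write a monomial (2.2) as $xh$ times a product of factors $u_j/h$ or $M_j/(xh)$. Split each factor into its *central part* $\varepsilon_j/h$ and a *remainder*. Then $F_k-F_k^0$ collects the products containing at least one remainder.

For $j\le K-2$, the central part is $O(h^{-j\nu})$ by (4.8), and the remainder is $O(h^{-(j-1)\nu})$ by (4.6). The indices add up to $k+1$. So if all of them are at most $K-2$, the term is $O(xh^{1-k\nu})$.

Otherwise one factor has index $j\ge K-1$, and the other indices add up to $k+1-j\le2$. If this factor is a remainder, (2.4) bounds the term by $Cx^{3/2}h^{-2\nu}\mathcal E_k^{1/2}$. If it is central, then one of the other factors is a remainder. By (4.4) and (4.5), the term is then bounded by
$$Cx\varepsilon s^{-j}h^{-(k-j)\nu}\lesssim x\varepsilon s^{-k-1/8}.\qquad∎$$

### 5.2. Lyapunov monotonicity for the high order energies

**Proposition 5.2.** *A trapped solution satisfies $\mathcal E_{K-2}\le A+O(T^{1/2})$. Moreover:*

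*(i) if $n<\frac32$, then $\mathcal E_K\lesssim s^{-3/2-2\eta}$;*

*(ii) if $n>\frac32$, then $\mathcal E_K\lesssim1$;*

*(iii) if $n=\frac32$, then $\mathcal E_k\lesssim\varepsilon^2s^{-2k-1}$ for $k=K-1$ and $k=K$.*

*Proof.* We insert (2.6) and (5.1) in (2.3). By (2.7) and (4.5), the four resulting integrals satisfy
$$\varepsilon^4s^{-2k-2}\int x^2h^{-n-2}\lesssim\varepsilon^{7/2-n}s^{-2k-2},$$
$$\int x^2h^{2-n-2k\nu}\lesssim|\log s|\big(1+\varepsilon^{7/2-n}s^{-2k-1/4}\big),$$
$$\varepsilon^2s^{-2k-1/4}\int x^2h^{-n}\lesssim|\log s|\,s^{-2k-1/4}\big(\varepsilon^2+\varepsilon^{7/2-n}\big),$$
$$\mathcal E_k\int x^3h^{-n-4\nu}\lesssim\mathcal E_k .$$
The last bound holds because $n+4\nu<2$. Summing over the indices up to $k$, we obtain
$$\dot{\mathcal E}_k\lesssim\mathcal E_k+s^{-1/2}+\varepsilon^{7/2-n}s^{-2k-2}+\varepsilon^2s^{-2k-1/2}. \tag{5.2}$$

Take first $k=K-2$. By (1.1), (1.2) and (4.5), the last two terms in (5.2) are $O(s^{-2\eta})$, also when $n=\frac32$. So $\dot{\mathcal E}_{K-2}\lesssim s^{-1/2}$, which gives the first claim.

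Now take $k=K$ and $n\ne\frac32$. The third term in (5.2) is at most $1$ by (1.2). If $n>\frac32$, the fourth term is smaller than the third. If $n<\frac32$, it is at most $s^{-5/2-2\eta}$. Gronwall's lemma and Proposition 3.1(iii) give (i) and (ii).

Finally let $n=\frac32$ and $k\in\{\ell,\ell+1\}$, and put $W=\varepsilon^2s^{-2k-1}$. By (4.5), $W\ge1$. By (4.4),
$$s\dot W\ge(2k+1-2\ell-2\eta)W\ge\tfrac12W .$$
So (5.2) reads $\dot{\mathcal E}_k\lesssim\mathcal E_k+\dot W$. Since $\mathcal E_k(0)\le AW(0)$, Gronwall's lemma gives (iii). ∎

### 5.3. Improved modulation for the last parameter

**Lemma 5.3.** *A trapped solution satisfies $|D|\lesssim\omega(s)$.*

*Proof.* By (4.4) it suffices to prove that $|y_K|\lesssim\omega(s)\,ys^{-K}$. By (4.5) and $K\ge\ell+1$,
$$ys^{-K}\ge s^{-1+\eta}. \tag{5.3}$$

**Step 1. The case $n<\frac32$.** Here $y=\varepsilon$. By (2.4), Proposition 5.2(i) and (5.3),
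$$|y_K|\lesssim s^{-3/4-\eta}\le s^{1/4-2\eta}\,ys^{-K}.$$

**Step 2. An identity for $n\ge\frac32$.** At a fixed time let $\psi(x)=x\chi(x/\xi)$, where $\xi=1$ if $n>\frac32$ and $\xi=s$ if $n=\frac32$. We have $\psi(0)=u_{K-1}'(0)=0$, and $\psi$ vanishes near $1$. So (2.1) gives
$$\int\psi h^{-n}(M_K+F_{K-1})=-\int\psi''u_{K-1}'=O\big(\xi^{-1/2}\mathcal E_{K-1}^{1/2}\big).$$
Set
$$I=\int\psi h^{-n}(\varepsilon_Kx+F_{K-1}^0).$$
We estimate the difference of these two integrals by (2.4) and by (5.1) with $k=K-1$. By (2.7), (4.5) and (5.3), the first two terms of (5.1) contribute at most
$$C|\log s|\big(1+ys^{-K+7/8}\big)\lesssim s^{1/2}ys^{-K}.$$
Therefore
$$|I|\lesssim s^{1/2}ys^{-K}+\xi^{-1/2}\mathcal E_{K-1}^{1/2}+\int_0^\xi x^{5/2}h^{-n}\Big(\mathcal E_K^{1/2}+h^{-2\nu}\mathcal E_{K-1}^{1/2}\Big)dx . \tag{5.4}$$
By Lemmas 4.3 and 4.4, the hypotheses of Lemma 2.2 hold with $x_1=1$ and $j=K-1$.

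**Step 3. The case $n>\frac32$.** The energies are bounded, so the second term in (5.4) is $O(s^{1/2}ys^{-K})$ by (5.3). Since $(K-3)\nu\ge\frac34$, we have $x^{1/2}h^{-2\nu}\lesssim h^{1-(K-1)\nu}$. The last term in (5.4) is thus bounded by $C\int x^2h^{1-n-(K-1)\nu}$, which was estimated in Step 2. Hence $|I|\lesssim s^{1/2}ys^{-K}$, and Lemma 2.2(i) concludes.

**Step 4. The case $n=\frac32$.** Here $y=\varepsilon$, $\xi=s$ and $4\nu\le\frac14$. Hence
$$\int_0^sx^{5/2}h^{-3/2}\lesssim s^{1/2},\qquad \int_0^sx^{5/2}h^{-3/2-2\nu}\lesssim1 .$$
By Proposition 5.2(iii), (5.4) becomes $|I|\lesssim\varepsilon s^{-K}$. Lemma 2.2(ii) then gives $|\log s|\,|\varepsilon_K|\lesssim\varepsilon s^{-K}$. ∎

### 5.4. End of the proof of Proposition 4.2

**Lemma 5.4 (Characterization of the exit).** *For $T$ small enough, a trapped solution satisfies all the bounds of Definition 4.1 with strictly better constants, except possibly $|U^u|\le\delta$. Whenever $|U^u|=\delta$, one has $\frac{\rm d}{{\rm d}t}|U^u|^2>0$.*

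*Proof.* Proposition 5.2 improves (T3). For $0\le j\le K-3$ we have $\partial_t\tilde u_j=\tilde u_{j+1}$, so (4.6) gives
$$|\tilde u_j(t,x)-\tilde u_j(0,x)|\lesssim Tx^{2-2j\nu}.$$
With Proposition 3.1(ii), this improves (T2).

Lemma 5.3 gives $|D|\lesssim\omega(T)$, which tends to zero with $T$. For $i>\ell$, (4.2) and (4.3) then give $|U_i|\lesssim\omega(T)$. By (4.3), $c_\ell$ cannot reach zero before time $T$. Finally, if $|U^u|=\delta$, then (4.3) gives
$$s\frac{\rm d}{{\rm d}t}|U^u|^2\ge2\delta^2-C\delta\,\omega(T)>0 .\qquad∎$$

*Proof of Proposition 4.2.* Suppose that no $\zeta$ with $|\zeta|\le2\delta$ gives a solution trapped on all of $[0,T)$.

If $|U^u(0)|\le\delta$, the solution is trapped at $t=0$ by Proposition 3.1 and (4.2). While trapped it satisfies $h\ge s^{p+\eta}$, so it cannot cease to exist before $T$. By Lemma 5.4 it can leave the trapped regime only through $|U^u|=\delta$.

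Hence for every $\zeta$ there is a first time $t^*(\zeta)\in[0,T)$ at which $|U^u|\ge\delta$. The crossing of the sphere $|U^u|=\delta$ is transversal by Lemma 5.4, and solutions depend continuously on $\zeta$ in $C^\infty$. So $t^*$ is continuous, and so is the map
$$\Phi(\zeta)=\frac{U^u(t^*(\zeta))}{|U^u(t^*(\zeta))|}$$
from the closed ball $\{|\zeta|\le2\delta\}$ to $\mathbb S^{\ell-1}$.

For $|\zeta|=2\delta$, (4.2) gives $|U^u(0)-\zeta|<\delta$, and thus $t^*(\zeta)=0$. On the boundary sphere, $\Phi$ is therefore homotopic to $\zeta/|\zeta|$ and has degree one. By Brouwer's theorem such a map has no continuous extension to the ball, a contradiction.

So some solution is trapped on all of $[0,T)$. The bound on $D$ is Lemma 5.3. ∎

## Appendix A. Optimality of the range for bounded curvature

The following lemma is a direct consequence of the entropy found in [7].

**Lemma A.1.** *Let $n\ge2$, and let $h$ be a smooth positive solution of (TF) with (N) on $[0,T)$. If $\partial_x^2h$ is bounded from above, then $\inf h>0$.*

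*Proof.* Extend $h$ periodically by reflection, and integrate over a period. Let $\kappa=(n-\frac32)(n-\frac12)>0$. Integration by parts gives $\int h^{-3/2}h'^2h''=\frac12\int h^{-5/2}h'^4$, and hence
$$\frac{\rm d}{{\rm d}t}\int h^{3/2-n}=\kappa\int h^{-1/2}h'h'''=-\kappa\int h^{-1/2}\Big(h''-\frac{h'^2}{2h}\Big)^2\le0 .$$
Suppose that $h''\le2B$ with $B>0$, and that $h(t)$ attains its minimum $m$ at $x_m$. Then $h\le m+B(x-x_m)^2$. So $\int_0^1(m+Bx^2)^{3/2-n}dx$ is bounded uniformly in $t$. For $n\ge2$ this integral diverges as $m\to0$. ∎

## References

[1] R. Almgren, A. Bertozzi, M. Brenner, *Stable and unstable singularities in the unforced Hele-Shaw cell*, Phys. Fluids 8 (1996).

[2] H. Amann, *Nonhomogeneous linear and quasilinear elliptic and parabolic boundary value problems*, in Function Spaces, Differential Operators and Nonlinear Analysis, Teubner, 1993.

[3] E. Beretta, M. Bertsch, R. Dal Passo, *Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation*, Arch. Rational Mech. Anal. 129 (1995).

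[4] F. Bernis, A. Friedman, *Higher order nonlinear degenerate parabolic equations*, J. Differential Equations 83 (1990).

[5] A. Bertozzi, *Symmetric singularity formation in lubrication-type equations for interface motion*, SIAM J. Appl. Math. 56 (1996).

[6] A. Bertozzi, *The mathematics of moving contact lines in thin liquid films*, Notices Amer. Math. Soc. 45 (1998).

[7] A. Bertozzi, M. Brenner, T. Dupont, L. Kadanoff, *Singularities and similarities in interface flows*, in Trends and Perspectives in Applied Mathematics, Springer, 1994.

[8] C. Collot, *Nonradial type II blow up for the energy-supercritical semilinear heat equation*, Anal. PDE 10 (2017).

[9] P. Constantin, T. Dupont, R. Goldstein, L. Kadanoff, M. Shelley, S.-M. Zhou, *Droplet breakup in a model of the Hele-Shaw cell*, Phys. Rev. E 47 (1993).

[10] P. Constantin, T. Elgindi, H. Nguyen, V. Vicol, *On singularity formation in a Hele-Shaw model*, Comm. Math. Phys. 363 (2018).

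[11] T. Dupont, R. Goldstein, L. Kadanoff, S.-M. Zhou, *Finite-time singularity formation in Hele-Shaw systems*, Phys. Rev. E 47 (1993).

[12] M. Hadžić, P. Raphaël, *On melting and freezing for the 2D radial Stefan problem*, J. Eur. Math. Soc. 21 (2019).

[13] M. Herrero, J. Velázquez, *Explosion de solutions d'équations paraboliques semilinéaires supercritiques*, C. R. Acad. Sci. Paris Sér. I 319 (1994).

[14] T. Hou, X. Qin, P. Song, Z. Wang, *On the stability of type II blowup for the Keller–Segel system in high dimensions*, arXiv:2609.16467.

[15] R. Laugesen, *New dissipated energies for the thin fluid film equation*, Commun. Pure Appl. Anal. 4 (2005).

[16] F. Merle, P. Raphaël, I. Rodnianski, *Type II blow up for the energy supercritical NLS*, Camb. J. Math. 3 (2015).

[17] P. Raphaël, R. Schweyer, *Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow*, Anal. PDE 7 (2014).
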